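\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\cB{\mathcal{B}}
\def\cV{\mathcal{V}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\bm{\mathbf{m}}
\def\Gr{\mathrm{Gr}}
\def\wt{\mathrm{wt}}
\def\dir{\mathrm{dir}}
\def\val{\mathrm{val}}
\def\ord{\mathrm{ord}}
\def\pr{\mathrm{pr}}

\title{A geometric formula for Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the equal parameter Macdonald polynomials of every Lie type are integrals over
Schubert cells in the loop Grassmannian of a $p$-adic field. The residue field has $t^{-1}$
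elements and $q$ records an order of contact with the boundary. Alcove walks, with folds of
both signs, index the pieces of a decomposition of the cell, and the terms of the Ram--Yip
formula are the volumes of these pieces. This answers a question of Ram and Yip. At $q=t$ the
integrals compute Lusztig's $q$-analogues of weight multiplicity. At $t=0$ they extend the
Mirkovi\'c--Vilonen count of weight multiplicities to local Weyl modules: the graded character
of such a module counts the divisorial valuations of least possible log discrepancy on a
Schubert variety.
\end{abstract}

\section{Introduction}

Several specializations of the Macdonald polynomials $P_\lambda(q,t)$ \cite{Mac2} come from the
geometry of the loop Grassmannian. At $q=0$ they count points: $P_\lambda(0,t)$ is the Satake
transform of an orbit $\Gr^\lambda$ over the field with $t^{-1}$ elements \cite{Mac1}. At $q=t=0$
they count irreducible components, by the theorem of Mirkovi\'c and Vilonen \cite{MV}. For general
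$q$ and general Lie type one usually reaches them through the double affine Hecke algebra,
in which $q$ is only a parameter.

Ram and Yip \cite{RY} used that algebra to write the Macdonald polynomials as sums over alcove walks.
A step of such a walk either crosses a wall or folds against it, and folds on both sides of the wall
are allowed. Walks with only positive folds were already known to describe the
Mirkovi\'c--Vilonen intersections \cite{GL}, \cite{Sc}, \cite{PRS}. Ram and Yip asked whether walks
with folds of both signs have a comparable meaning for a reductive group over a two dimensional
local field, and whether their formula comes from a geometric decomposition. We show that the answer
to both questions is yes.

Let $F$ be a nonarchimedean local field whose residue field $\Bbbk$ has $t^{-1}$ elements. The
$F$-points of the loop Grassmannian form a flag variety over the two dimensional local field
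$F((\epsilon))$. A point $x$ of $\Gr^\lambda(F)$ has a reduction $\bar x$ over $\Bbbk$, which may fall
into the boundary of $\Gr^\lambda$. Let $\deg x$ be the order of contact of $x$ with the boundary, and
let $\wt(\bar x)$ be the label of the semi-infinite orbit through $\bar x$. Theorem \ref{P} says that
$$
P_\lambda(q,t)=\int_{\Gr^\lambda(F)} q^{\deg x}\;
t^{\langle \wt(\bar x)-\lambda,\rho^\vee\rangle}\,X^{\wt(\bar x)}\,d\mathrm{vol}(x)
$$
for a natural measure $\mathrm{vol}$ which does not depend on $q$. Theorem \ref{E} is the
corresponding statement for the nonsymmetric polynomials $E_\mu$. Neither integral involves a reduced
word. A choice of reduced word cuts the domain into pieces indexed by alcove walks
(Theorem \ref{main}), and in the integral for $E_\mu$ each piece contributes one term of the Ram--Yip
formula. A negative fold occurs at a step where a gallery over $F$ degenerates on reduction to $\Bbbk$.

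At $q=0$ only the points which stay away from the boundary contribute, and we recover Macdonald's
formula for the spherical function. For general $q$ the points with a prescribed reduction give the
coefficients of $P_\lambda(q,t)$ in the Hall--Littlewood basis (Corollary \ref{Z}). These coefficients
are therefore nonnegative and increase with $q$. At $q=t$ they are the Kostka--Foulkes polynomials, so
the intersection cohomology stalks of the Schubert variety $\overline{\Gr^\lambda}$ are computed by
$p$-adic volumes.

At $t=0$ the polynomial $P_\lambda(q,0)$ is the graded character of the local Weyl module of the
current algebra \cite{LNSSS}, \cite{CI}. Theorem \ref{MVthm} gives it a description in the style of
Mirkovi\'c and Vilonen. A divisorial valuation on $\overline{\Gr^\lambda}$ which is centred in the
semi-infinite orbit of weight $\nu$ has log discrepancy at least $\langle\lambda-\nu,\rho^\vee\rangle$.
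The valuations which attain this bound, graded by their order of contact with the boundary, are counted
by the $\nu$ weight space of the local Weyl module. Those of degree $0$ are the Mirkovi\'c--Vilonen
cycles. The others lie over the boundary, and a second form of the theorem counts the irreducible
constituents of the module in the same way.

The closest earlier result is due to Mellit \cite{Me}. He obtained the modified Macdonald polynomials
of type $GL_n$ by counting nilpotent matrices over a power series ring, weighted by their failure to be
generic at the closed point. Our statistic $\deg$ is modelled on his. The rank one integral that we use
is the one in Casselman's computation of intertwining operators \cite{Ca}. Kapranov \cite{Ka} used such
operators to relate double affine Hecke algebras to two dimensional local fields; see also \cite{BKP}.
The charts in Theorem \ref{main} are the Bott--Samelson charts of Gaussent and Littelmann \cite{GL},
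used over a valuation ring. Weighting the boundary divisors of a resolution by their discrepancies is
the method of Batyrev \cite{Ba}, which Rim\'anyi and Weber \cite{RW} applied to Bott--Samelson
varieties. A different geometric construction, by Euler characteristics on Laumon spaces, is given
for type $GL_n$ in \cite{BFS}.

We treat only the case in which all the parameters $t_i$ are equal. Our proofs take the Ram--Yip formula
as input and do not reprove it. Theorem \ref{MVthm} is a statement about graded characters: we do not
construct an action of the current algebra on the span of the valuations.

\section{Affine Weyl groups, loop groups and valued fields}

This section fixes the notation for alcove walks and for Schubert cells. It ends with
Theorem \ref{main}, which decomposes a Schubert cell over an arbitrary valued field. We apply that
theorem to a local field in Section 3 and to a function field in Section 4.

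\subsection{Affine Weyl groups and alcove walks}

Let $R\subseteq\fh_\RR^*$ be a reduced irreducible root system with simple roots
$\alpha_1,\ldots,\alpha_n$, Weyl group $W_0$, weight lattice $P$ and root lattice $Q$. Let $w_0$ be the
longest element of $W_0$, and let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and
coroots. Let $\varphi^\vee$ be the highest coroot, let $\varphi$ be the root whose coroot it is, and let
$h=1+\langle\rho,\varphi^\vee\rangle$ be the Coxeter number.

The \emph{affine coroots} are the functions
$$
\gamma^\vee+jd:\ x\longmapsto\langle x,\gamma^\vee\rangle+j,\qquad \gamma\in R,\ j\in\ZZ,
$$
on $\fh_\RR^*$. The simple ones are $\alpha_0^\vee=-\varphi^\vee+d$ and
$\alpha_1^\vee,\ldots,\alpha_n^\vee$, and the corresponding reflections $s_0,\ldots,s_n$ generate the
affine Weyl group $W=Q\rtimes W_0$. We identify $z\in W$ with the image under $z$ of the fundamental
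alcove. Let $\Lambda_0$ take the value $1$ on $d$ and $0$ on $R^\vee$, and put
$\hat\rho=\rho+h\Lambda_0$. Then $\langle\hat\rho,\alpha_i^\vee\rangle=1$ for $i=0,\ldots,n$.

Fix a dominant weight $\omega$ which is zero or minuscule, and let $g$ be the length zero element of
$P\rtimes W_0$ with $g\cdot0=\omega$. The weights $\lambda,\mu,\nu,\kappa$ below belong to
$\omega+Q=W\omega$. This is no restriction, since the cosets $\omega+Q$ cover $P$.

Let $w_\mu$ be the shortest element of $W$ with $w_\mu\omega=\mu$. Then $w_\mu g$ is the shortest
element of the coset $X^\mu W_0$, where $X^\mu$ is the translation by $\mu$. Fix a reduced word
$w_\mu=s_{i_1}\cdots s_{i_\ell}$ and set
\begin{equation}\label{je}
\beta_k^\vee=s_{i_\ell}\cdots s_{i_{k+1}}\alpha_{i_k}^\vee,\qquad
j_k=\langle\Lambda_0+\omega,\beta_k^\vee\rangle,\qquad
e_k=hj_k-\langle\hat\rho,\beta_k^\vee\rangle .
\end{equation}
Since $g$ fixes $\hat\rho$, we have $g^{-1}\beta_k^\vee=-\gamma_k^\vee+j_kd$ for a coroot $\gamma_k^\vee$
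with $e_k=\langle\rho,\gamma_k^\vee\rangle$. The alcove $(w_\mu g)^{-1}$ lies in the dominant chamber, so
\begin{equation}\label{pos}
j_k\ge1\qquad\hbox{and}\qquad e_k\ge 1
\end{equation}
(see \cite[Remark 3.3]{RY}).

An \emph{alcove walk} beginning at $z_0\in W_0$ is a sequence $p=(z_0,z_1,\ldots,z_\ell)$ in which
either $z_k=z_{k-1}s_{i_k}$ (a \emph{crossing}) or $z_k=z_{k-1}$ (a \emph{fold}). Let $\cB(z_0)$ be the
set of these walks. Define $\wt(p)\in P$ and $\dir(p)\in W_0$ by
$z_\ell g=X^{\wt(p)}\dir(p)$, so that $\wt(p)=z_\ell\omega$.

An \emph{orientation} chooses a positive side of each affine hyperplane. We use two.
\begin{itemize}
\item In the \emph{periodic orientation}, the positive side of the zero set of $\gamma^\vee+jd$, for
$\gamma>0$, is the side on which this function is positive.
\item In the \emph{Bruhat orientation}, the positive side is the one which does not contain the
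fundamental alcove.
\end{itemize}
Step $k$ of $p$ is \emph{positive} if $z_k$ is on the positive side of the wall between $z_{k-1}$ and
$z_{k-1}s_{i_k}$, and \emph{negative} otherwise. Let $n^+(p)$ and $n^-(p)$ be the numbers of positive and
negative crossings, and let $f(p)$ be the number of folds. For the periodic orientation,
\begin{equation}\label{signed}
n^+(p)-n^-(p)=2\langle\wt(p),\rho^\vee\rangle-\ell(\dir(p))+\ell(z_0).
\end{equation}
Indeed, the function $\sum_{\gamma>0}\lfloor\langle x,\gamma^\vee\rangle\rfloor$ goes up by $1$ at a positive
crossing and down by $1$ at a negative one, and it equals $2\langle\nu,\rho^\vee\rangle-\ell(u)$ on the
alcove $X^\nu u$, for $\nu\in P$ and $u\in W_0$.

A \emph{labelled walk} $(p,\bm)$ is a walk together with an integer $m_k\ge0$ for each positive fold and
an integer $m_k\ge1$ for each negative fold. Put $m_k=0$ at the crossings, and
\begin{equation}\label{adef}
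a(p,\bm)=n^-(p)+\sum_k m_ke_k .
\end{equation}

\subsection{Loop groups and Schubert cells}

Let $G$ be the simply connected Kac--Moody group whose real coroots are the affine coroots above. It is
an affine Kac--Moody form of a loop group, which is twisted when $R$ is not simply laced \cite{PR}. The
facts recalled in this subsection are standard; see \cite{Ti}, \cite{Ku} and \cite{Mar}.

For a field $F$, the group $G(F)$ has a torus $T(F)$, root subgroups $x_\eta(F)$, and a Borel subgroup
$B(F)=T(F)U(F)$. If the real root $\eta$ has coroot $\eta^\vee=\gamma^\vee+jd$, then $T(F)$ acts on
$x_\eta(F)$ through $\gamma$. Write $x_{\pm i}=x_{\pm\alpha_i}$, and choose the representatives $n_i$ of the
$s_i$ so that
\begin{equation}\label{sl2}
x_{-i}(\xi)=x_i(\xi^{-1})\,n_i\,\alpha_i^\vee(\xi)\,x_i(\xi^{-1}),\qquad\hbox{for $\xi\in F^\times$.}
\end{equation}
For $z\in W$ let $\dot z$ be the product of the $n_i$ along a reduced word. For each $i$ there is a
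decomposition
\begin{equation}\label{Ui}
U(F)=x_i(F)\ltimes U^i(F),\qquad\hbox{with $U^i(F)$ normalized by $n_i$.}
\end{equation}
Let $G_0$ be the finite dimensional Chevalley group generated by $x_{\pm1},\ldots,x_{\pm n}$.

Let $V$ be the integrable module of highest weight $\Lambda_0+\omega$, let $v_\omega$ be a highest weight
vector, and let $V_\ZZ$ be the lattice generated from $v_\omega$ by divided powers. The operators
$x_\eta(c)$ on $V_F=V_\ZZ\otimes F$ have matrix coefficients in $\ZZ[c]$. The module is graded by
\emph{weights} in $P$ and by \emph{depth}, the number of times that $\alpha_0$ is subtracted from the highest
weight. The extremal vector $v_\mu=\dot w_\mu v_\omega$ has weight $\mu$.

The orbit $\Gr(F)=G(F)[v_\omega]\subseteq\PP(V_F)$ is a component of the \emph{loop Grassmannian}. It is the
disjoint union of the \emph{Schubert cells} $C_\mu(F)=U(F)[v_\mu]$. Each $x\in C_\mu(F)$ is spanned by exactly
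one vector of the form
\begin{equation}\label{vc}
v(x)=x_{i_1}(c_1)n_{i_1}\cdots x_{i_\ell}(c_\ell)n_{i_\ell}\,v_\omega,\qquad c_1,\ldots,c_\ell\in F.
\end{equation}
This vector is the element of $x$ whose $v_\mu$-coordinate is $1$, so it does not depend on the reduced word.
The partial products in \eqref{vc} identify $C_\mu(F)$ with the set of galleries of type $(i_1,\ldots,i_\ell)$
in $G(F)/B(F)$ which begin at $B(F)$ and never repeat a chamber. The group $U_\mu(F)$ generated by the
$x_\eta(F)$ with $\eta^\vee$ positive and $\eta^\vee(\mu)<0$ is unipotent and acts simply transitively on
$C_\mu(F)$. For dominant $\kappa$ put
$$
\Gr^\kappa(F)=\bigsqcup_{\nu\in W_0\kappa}C_\nu(F).
$$
These sets are the orbits of the parabolic subgroup generated by $B(F)$ and $n_1,\ldots,n_n$. If $i\ge1$ and
$\langle\nu,\alpha_i^\vee\rangle<0$, then $w_\nu=s_iw_{s_i\nu}>w_{s_i\nu}$. The open cell of $\Gr^\kappa$ is
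$C_{w_0\kappa}$, and
\begin{equation}\label{open}
w_{w_0\kappa}\,g=X^{w_0\kappa},\qquad \ell(w_{w_0\kappa})=2\langle\kappa,\rho^\vee\rangle .
\end{equation}

For $y=[v]\in\PP(V_F)$, let $\wt(y)$ be the highest weight, in the dominance order, at which $v$ has a nonzero
component, if there is such a weight. Theorem \ref{main}(b), applied to the trivial valuation, shows that
$\wt(y)$ exists for every $y\in\Gr(F)$. The fibres of $\wt$ are the semi-infinite orbits.

\subsection{Valued fields}

Let $F$ have a valuation $\val\colon F^\times\to\ZZ$, which need not be surjective, with valuation ring $O$,
maximal ideal $\fm$ and residue field $\Bbbk$. For $v\in V_F$ let $\val(v)$ be the least valuation of a
coordinate of $v$ in a basis of $V_\ZZ$. The \emph{reduction} $\bar x\in\PP(V_\Bbbk)$ of a point $x\in\PP(V_F)$
is obtained by reducing a spanning vector of valuation $0$. The \emph{height} of $x\in C_\mu(F)$ is
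$$
H(x)=-\val\bigl(v(x)\bigr)\ \ge0 .
$$

Fix an orientation and $z_0\in W_0$. For $p\in\cB(z_0)$ put
$$
g_k(\xi)=\begin{cases}x_{i_k}(\xi)n_{i_k},&\hbox{if step $k$ is a crossing,}\\
x_{-i_k}(\xi),&\hbox{if step $k$ is a fold,}\end{cases}
\qquad
x_p(\xi_1,\ldots,\xi_\ell)=g_1(\xi_1)\cdots g_\ell(\xi_\ell)[v_\omega].
$$
Let $D_p$ be the set of $(\xi_1,\ldots,\xi_\ell)$ in which each $\xi_k$ lies in the set prescribed by step $k$:
$$
\begin{array}{cccc}
\hbox{positive crossing}&\hbox{negative crossing}&\hbox{positive fold}&\hbox{negative fold}\\[2pt]
O&\fm&O\setminus\{0\}&\fm\setminus\{0\}.
\end{array}
$$
Setting $m_k=\val(\xi_k)$ at the folds attaches a labelled walk $(p,\bm)$ to each point of $D_p$.

\begin{thm}\label{main}
Fix $\mu$, a reduced word for $w_\mu$, an orientation and $z_0\in W_0$.
\begin{enumerate}
\item[(a)] The maps $x_p$ give a bijection $\bigsqcup_{p\in\cB(z_0)}D_p\to C_\mu(F)$.
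\end{enumerate}
Let $x=x_p(\xi)$ with $\xi\in D_p$, and let $(p,\bm)$ be its labelled walk.
\begin{enumerate}
\item[(b)] For the periodic orientation, $\wt(\dot z_0\bar x)=\wt(p)$. For the Bruhat orientation,
$\dot z_0\bar x\in C_{\wt(p)}(\Bbbk)$.
\item[(c)] $H(x)=\sum_k m_kj_k$.
\item[(d)] The coordinates \eqref{vc} of $x$ are $c_k=L_k\cdot(b_k+\xi_k)$ at a crossing and
$c_k=L_k\cdot(b_k+\xi_k^{-1})$ at a fold. Here $L_k$ is a Laurent monomial in the fold variables among
$\xi_1,\ldots,\xi_{k-1}$, and $b_k$ is a polynomial over $\ZZ$ in $\xi_1,\ldots,\xi_{k-1}$ and the inverses of
those fold variables. Moreover
$$
dc_1\wedge\cdots\wedge dc_\ell=\pm\prod_{k\ \mathrm{a\ fold}}\xi_k^{\,e_k-hj_k-1}\ \
d\xi_1\wedge\cdots\wedge d\xi_\ell .
$$
\end{enumerate}
\end{thm}

\begin{proof}
(a) Build the gallery of $x$ one chamber at a time. Suppose that $z_0,\ldots,z_{k-1}$ and
$\xi_1,\ldots,\xi_{k-1}$ have been found, so that chamber $k-1$ is $g_1(\xi_1)\cdots g_{k-1}(\xi_{k-1})B$, and
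write $i=i_k$. The choices for chamber $k$ correspond to the cosets $x_i(c)n_iB$ with $c\in F$. By
\eqref{sl2}, $x_{-i}(\xi)B=x_i(\xi^{-1})n_iB$, so this set of cosets has the two partitions
$$
x_i(O)n_iB\ \sqcup\ x_{-i}(\fm\setminus\{0\})B
\qquad\hbox{and}\qquad
x_i(\fm)n_iB\ \sqcup\ x_{-i}(O\setminus\{0\})B .
$$
If $z_{k-1}$ is on the negative side of the wall, then step $k$ is a positive crossing or a negative fold, and
the first partition applies. Otherwise it is a negative crossing or a positive fold, and the second applies.
In both cases chamber $k$ determines $z_k$ and $\xi_k$, and conversely.

(b) Let $\eta_k=-z_k\alpha_{i_k}$. Moving the factors $\dot z_0$ and $n_{i_k}$ to the right gives
$$
\dot z_0\,g_1(\xi_1)\cdots g_\ell(\xi_\ell)v_\omega
=\pm\,x_{\eta_1}(\pm\xi_1)\cdots x_{\eta_\ell}(\pm\xi_\ell)\,v_{\wt(p)} .
$$
All the factors are automorphisms of $V_\ZZ\otimes O$. So this vector has valuation $0$, and its reduction is
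given by the same product with $\bar\xi_k$ in place of $\xi_k$. The factors from negative steps disappear,
since $\bar\xi_k=0$ there. The function $\eta_k^\vee$ is negative on the alcove $z_k$, so for a positive step
it is negative on the positive side of its zero set. In the periodic orientation this means that
$\eta_k^\vee=-\gamma^\vee+jd$ with $\gamma>0$. Then $x_{\eta_k}(\pm\bar\xi_k)-1$ lowers weights, and
$\wt(\dot z_0\bar x)=\wt(p)$. In the Bruhat orientation it means that $\eta_k^\vee$ is positive on the
fundamental alcove. Then $x_{\eta_k}(\pm\bar\xi_k)\in U(\Bbbk)$, and $\dot z_0\bar x\in C_{\wt(p)}(\Bbbk)$.

(c) and (d) We show by induction on $k$ that
\begin{equation}\label{straight}
g_1(\xi_1)\cdots g_k(\xi_k)=x_{i_1}(c_1)n_{i_1}\cdots x_{i_k}(c_k)n_{i_k}\cdot a_ku_k,
\qquad a_k\in T(F),\ u_k\in U(F),
\end{equation}
beginning with $a_0=u_0=1$. Write $i=i_k$ and define $b_k$ by $u_{k-1}\in x_i(b_k)U^i(F)$. By \eqref{Ui}, for
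$\zeta\in F$,
$$
a_{k-1}u_{k-1}\,x_i(\zeta)n_i\ \in\ x_i\bigl(\alpha_i(a_{k-1})(b_k+\zeta)\bigr)\,n_i\;s_i(a_{k-1})\,U(F).
$$
Take $\zeta=\xi_k$ at a crossing. At a fold take $\zeta=\xi_k^{-1}$ and use \eqref{sl2}. This gives
\eqref{straight}, with $c_k$ as stated, $L_k=\alpha_i(a_{k-1})$, and
\begin{equation}\label{torus}
a_k=s_i(a_{k-1})\ \ \hbox{at a crossing},\qquad a_k=s_i(a_{k-1})\,\alpha_i^\vee(\xi_k)\ \ \hbox{at a fold}.
\end{equation}
By induction, \eqref{straight} writes $u_{k-1}$ as a product of generators whose parameters are polynomials
of the kind described in (d). Since $b_k$ is a matrix coefficient of $u_{k-1}$ on the $\ZZ$-form of the $i$th
fundamental representation, it is also of this kind.

By \eqref{torus}, $a_\ell$ is the product of the $\beta_k^\vee(\xi_k)$ over the folds. Applying
\eqref{straight} to $v_\omega$ gives
$$
g_1(\xi_1)\cdots g_\ell(\xi_\ell)v_\omega=\prod_{k\ \mathrm{a\ fold}}\xi_k^{\,j_k}\cdot v(x).
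$$
The left side has valuation $0$, which proves (c).

The Jacobian matrix of $\xi\mapsto c$ is triangular, so its determinant is
$\pm\prod_kL_k\prod_{\mathrm{folds}}\xi_k^{-2}$. Since $s_i\hat\rho=\hat\rho-\alpha_i$, formula \eqref{torus}
says that $\hat\rho(a_k)/\hat\rho(a_{k-1})$ is $L_k^{-1}$ at a crossing and $L_k^{-1}\xi_k$ at a fold. Hence
$$
\prod_kL_k=\hat\rho(a_\ell)^{-1}\prod_{\mathrm{folds}}\xi_k
=\prod_{\mathrm{folds}}\xi_k^{\,1-\langle\hat\rho,\beta_k^\vee\rangle},
$$
and the last formula of (d) follows from \eqref{je}.
\end{proof}

\section{Macdonald polynomials}

We now integrate over the pieces of Theorem \ref{main} to obtain the nonsymmetric Macdonald polynomials
(Theorem \ref{E}) and the symmetric ones (Theorem \ref{P}).

Let $E_\mu$ be the nonsymmetric Macdonald polynomial of \cite[\S3]{RY}, with all $t_i$ equal to $t$, and let
$T_z$, for $z\in W_0$, be the basis of the finite Hecke algebra used there. We need two facts from that paper.
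The first is the Ram--Yip formula \cite[Theorems 2.2 and 3.1]{RY}, in which we have moved the length zero
factor $g$ to the right. For $z_0\in W_0$ and the periodic orientation,
\begin{equation}\label{RY}
T_{z_0}E_\mu=\sum_{p\in\cB(z_0)}X^{\wt(p)}\,t^{\frac12(\ell(\dir(p))-f(p))}
\prod_{\substack{k\ \mathrm{a\ positive}\\ \mathrm{fold}}}\frac{1-t}{1-q^{j_k}t^{e_k}}
\prod_{\substack{k\ \mathrm{a\ negative}\\ \mathrm{fold}}}\frac{(1-t)q^{j_k}t^{e_k}}{1-q^{j_k}t^{e_k}} .
\end{equation}
The second is that, for dominant $\lambda$,
\begin{equation}\label{symm}
\sum_{z\in W_0}t^{-\frac12\ell(w_0z)}\,T_zE_\lambda\quad\hbox{is a nonzero multiple of $P_\lambda(q,t)$.}
\end{equation}
We normalize the symmetric polynomial $P_\lambda(q,t)$ so that the coefficient of $X^\lambda$ is $1$.

In this section $F$ is a nonarchimedean local field with its normalized valuation, and
$$
|\Bbbk|=t^{-1},\qquad |\xi|=t^{\val(\xi)},\qquad 0\le q\le1\quad(\hbox{with } 0^0=1).
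$$
Give $O$ volume $1$, and let $dx$ be the measure $dc_1\cdots dc_\ell$ on $C_\mu(F)$. It is invariant under
$U(F)$, which acts on the coordinates $c_k$ by unitriangular substitutions, by \eqref{Ui}. So it is a Haar
measure for $U_\mu(F)$. By Theorem \ref{main}(c) and (d), in the coordinates $\xi\in D_p$,
\begin{equation}\label{density}
t^{hH(x)}dx=\prod_{k\ \mathrm{a\ fold}}|\xi_k|^{e_k-1}\ d\xi_1\cdots d\xi_\ell .
\end{equation}
Let $C(p,\bm)$ be the set of points with labelled walk $(p,\bm)$. The set $\fm$ has volume $t$ and the set of
elements of valuation $m$ has volume $(1-t)t^m$, so
\begin{equation}\label{piece}
\int_{C(p,\bm)}t^{hH(x)}dx=(1-t)^{f(p)}\,t^{a(p,\bm)} .
\end{equation}
In particular the set where $H=0$ has volume $1$, because each step offers either a positive crossing, of
volume $1$, or a negative crossing and a positive fold with $m_k=0$, of volumes $t$ and $1-t$. Hence $dx$ does
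not depend on the reduced word. For $y\in\Gr(\Bbbk)$ put
$$
\psi(y)=t^{\langle\wt(y),\rho^\vee\rangle}X^{\wt(y)} .
$$

\begin{thm}\label{E}
Let $\mu\in P$, $\ell=\ell(w_\mu)$ and $z_0\in W_0$. Then
$$
T_{z_0}E_\mu=t^{\frac12(\ell(z_0)-\ell)}\int_{C_\mu(F)}q^{H(x)}\,\psi(\dot z_0\bar x)\ t^{hH(x)}dx .
$$
For any reduced word, the piece $x_p(D_p)$ contributes exactly the term of \eqref{RY} indexed by $p$.
\end{thm}

\begin{proof}
On $x_p(D_p)$ the function $\psi(\dot z_0\bar x)$ is constant, by Theorem \ref{main}(b). By
Theorem \ref{main}(c) and \eqref{piece}, the integral over this piece is
$$
t^{\langle\wt(p),\rho^\vee\rangle+n^-(p)}X^{\wt(p)}\ (1-t)^{f(p)}\sum_{\bm}\prod_k(q^{j_k}t^{e_k})^{m_k}.
$$
The geometric series converge, by \eqref{pos}. They begin at $m_k=0$ for a positive fold and at $m_k=1$ for a
negative fold, so they give the two products in \eqref{RY}. Finally, $\ell=n^+(p)+n^-(p)+f(p)$ and
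\eqref{signed} give
$$
\tfrac12(\ell(z_0)-\ell)+\langle\wt(p),\rho^\vee\rangle+n^-(p)=\tfrac12\bigl(\ell(\dir(p))-f(p)\bigr).
\qedhere
$$
\end{proof}

\begin{remark}
The label $m_k$ is the order to which chambers $k-1$ and $k$ of the gallery of $x$ agree. If all the labels are
$0$, then the gallery does not degenerate on reduction and all folds are positive. This is the situation of
\cite{GL} and \cite{PRS}, and it is all that remains at $q=0$.
\end{remark}

Now let $\lambda$ be dominant. Let $\pr$ be the projection of $V$ onto the component which has the same depth
as $v_\lambda$. For $x=[v]\in\Gr^\lambda(F)$ define
$$
\deg x=\val(\pr\,v)-\val(v).
$$
The coordinates of $\pr$ cut out the boundary of $\Gr^\lambda$, so $\deg x$ is an order of contact with the
boundary. It is invariant under $G_0(O)$, which preserves both depth and valuation. The roots of $U_\lambda$
involve $\alpha_0$, because $\lambda$ is dominant. Hence $\pr\,v(x)=v_\lambda$ on $C_\lambda(F)$, and so
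$\deg=H$ there.

Choose a reduced word for $w_{w_0\lambda}$ whose first $r$ letters are nonzero and whose remaining letters form
a reduced word for $w_\lambda$. A point $x_p(\xi)$ of the open cell is the translate, by
$g_1(\xi_1)\cdots g_r(\xi_r)\in G_0(O)$, of a point of $C_\lambda(F)$. So Theorem \ref{main}(c) shows that
$\deg$ is constant on $C(p,\bm)$, with value
\begin{equation}\label{deg}
\deg(p,\bm)=\sum_{k>r}m_kj_k .
\end{equation}
For $\nu\in W_0\lambda$ let $M_\nu$ be the measure $q^{\deg x}\,t^{hH(x)}dx$ on $C_\nu(F)$, and let
$\overline M_\nu$ be its image under $x\mapsto\bar x$. This is a finitely supported measure on $\Gr(\Bbbk)$.

\begin{lemma}\label{inv}
The measure $\overline M_{w_0\lambda}$ is constant on each orbit $\Gr^\kappa(\Bbbk)$, and it is a positive
multiple of the average of $\overline M_\lambda$ over $G_0(\Bbbk)$.
\end{lemma}

\begin{proof}
The groups $T(O)$ and $x_\eta(O)$, for $\eta>0$, preserve $C_\nu(F)$, $dx$, $H$ and $\deg$. So each
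$\overline M_\nu$ is invariant under $B(\Bbbk)$.

Suppose that $i\ge1$ and $\langle\nu,\alpha_i^\vee\rangle<0$. Take a reduced word for $w_\nu$ with $i_1=i$, and
use the periodic orientation with $z_0=1$. For fixed $\xi_1$, the other variables run through the charts of
$C_{s_i\nu}(F)$ for walks beginning at $z_1\in W_0$, with the same numbers $j_k$ and $e_k$. So \eqref{density}
gives
\begin{equation}\label{rec}
M_\nu=\int_\fm\bigl(x_i(\xi)n_i\bigr)_*M_{s_i\nu}\;d\xi+\int_O x_{-i}(\xi)_*M_{s_i\nu}\;|\xi|^{e_1-1}d\xi .
\end{equation}

Put $\mu=w_0\lambda$. We show that $\overline M_\mu$ is invariant under $n_i$ for $i=1,\ldots,n$. Suppose first
that $\langle\mu,\alpha_i^\vee\rangle<0$, and take $\nu=\mu$ in \eqref{rec}. By \eqref{open},
$g^{-1}\beta_1^\vee=-X^{-\mu}\alpha_i^\vee\in-\alpha_i^\vee+\ZZ d$, so $e_1=1$. Therefore
$$
\overline M_\mu=t\sum_{b}\,b_*\overline M_{s_i\mu},
$$
where $b$ runs over $n_i$ and the elements of $x_{-i}(\Bbbk)$. These are coset representatives for $B(\Bbbk)$
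in the parabolic subgroup generated by $B(\Bbbk)$ and $n_i$, so the sum is invariant under that subgroup.
Suppose next that $\langle\mu,\alpha_i^\vee\rangle=0$. Then $n_i$ fixes $v_\mu$ and normalizes $U_\mu(F)$. It
has finite order, so it preserves $dx$, and it also preserves $H$ and $\deg$. This proves the invariance, and
with it the first assertion.

By iterating \eqref{rec}, $M_\mu$ is an integral of translates of $M_\lambda$ by elements of $G_0(O)$, against
a nonzero finite measure. Reduce, and average over $G_0(\Bbbk)$. The averaging does not change
$\overline M_\mu$, and this gives the second assertion.
\end{proof}

Let $\mathrm{vol}$ be the measure on $\Gr^\lambda(F)$ which equals $t^{hH(x)}dx$ on the open cell
$C_{w_0\lambda}(F)$ and gives the other cells measure $0$.

\begin{thm}\label{P}
For every dominant weight $\lambda$,
$$
P_\lambda(q,t)=t^{-\langle\lambda,\rho^\vee\rangle}\int_{\Gr^\lambda(F)}q^{\deg x}\,\psi(\bar x)\ d\mathrm{vol}(x).
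$$
\end{thm}

\begin{proof}
By \eqref{piece} and \eqref{deg}, the right side is
\begin{equation}\label{Psum}
\sum_{(p,\bm)}X^{\wt(p)}\,q^{\deg(p,\bm)}\,t^{a(p,\bm)-\langle\lambda-\wt(p),\rho^\vee\rangle}(1-t)^{f(p)},
\end{equation}
summed over the labelled walks of type $w_{w_0\lambda}$ which begin at $1$, for the periodic orientation. This
is a rational function of $q$ and $t$ which does not depend on $F$.

Let $B_0\subseteq B(\Bbbk)$ and $U_0^-$ be the Borel subgroup and the opposite maximal unipotent subgroup of
$G_0(\Bbbk)$. Then $G_0(\Bbbk)$ is the disjoint union of the sets $U_0^-\dot zB_0$, for $z\in W_0$, of sizes
$t^{-\ell(w_0z)}|B_0|$. The function $\psi$ is invariant under $U_0^-$, and $\overline M_\lambda$ is invariant
under $B_0$. So, by Lemma \ref{inv}, the integral is a multiple of
$$
\sum_{z\in W_0}t^{-\ell(w_0z)}\int_{C_\lambda(F)}q^{H(x)}\,\psi(\dot z\bar x)\ t^{hH(x)}dx .
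$$
By Theorem \ref{E} this is a power of $t$ times the sum in \eqref{symm}. Hence \eqref{Psum} is a multiple of
$P_\lambda(q,t)$ wherever the latter is defined.

It remains to find the coefficient of $X^{w_0\lambda}$ in \eqref{Psum}. A walk with a fold ends at an element
shorter than $w_{w_0\lambda}$, so only the walk without folds has weight $w_0\lambda$. By \eqref{signed} and
\eqref{open}, all $2\langle\lambda,\rho^\vee\rangle$ of its crossings are negative. So the coefficient is $1$.
Since $t^{-1}$ can be any prime power, \eqref{Psum} equals $P_\lambda(q,t)$ as a rational function.
\end{proof}

The polynomials $P_\kappa(0,t)$ are the Hall--Littlewood polynomials. Define $Z_{\lambda\kappa}(q,t)$ by
$$
P_\lambda(q,t)=\sum_\kappa Z_{\lambda\kappa}(q,t)\,P_\kappa(0,t).
$$

\begin{cor}\label{Z}
For dominant $\lambda$ and $\kappa$,
$$
Z_{\lambda\kappa}(q,t)=t^{-\langle\lambda+\kappa,\rho^\vee\rangle}
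\int_{\{x\in\Gr^\lambda(F)\,:\ \bar x=[v_\kappa]\}}q^{\deg x}\ d\mathrm{vol}(x).
$$
For each $\nu\in W_0\kappa$ there is an identity of rational functions
\begin{equation}\label{Zsum}
t^{\langle\lambda+\kappa,\rho^\vee\rangle-\ell(w_\nu)}\,Z_{\lambda\kappa}(q,t)
=\sum_{\wt(p)=\nu}q^{\deg(p,\bm)}\,t^{a(p,\bm)}(1-t)^{f(p)},
\end{equation}
where the sum is over the labelled walks of type $w_{w_0\lambda}$ which begin at $1$, for the Bruhat orientation.
\end{cor}

\begin{proof}
If $\deg x=0$ then $m_k=0$ for all $k>r$. By Theorem \ref{main}(d), $x$ is then a $G_0(O)$-translate of a point
of $C_\lambda(F)$ with coordinates in $O$, so $\bar x\in\Gr^\lambda(\Bbbk)$. Thus at $q=0$ the measure
$\overline M_{w_0\lambda}$ is supported on $\Gr^\lambda(\Bbbk)$. It is constant there by Lemma \ref{inv}, and the
walk without folds shows that its value is $t^{2\langle\lambda,\rho^\vee\rangle}$. So Theorem \ref{P} at $q=0$
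is Macdonald's formula
$$
P_\kappa(0,t)=t^{\langle\kappa,\rho^\vee\rangle}\sum_{y\in\Gr^\kappa(\Bbbk)}\psi(y).
$$
For general $q$, Theorem \ref{P} and Lemma \ref{inv} now give
$$
P_\lambda(q,t)=\sum_\kappa t^{-\langle\lambda+\kappa,\rho^\vee\rangle}\,
\overline M_{w_0\lambda}\bigl([v_\kappa]\bigr)\,P_\kappa(0,t),
$$
which is the first formula. The cell $C_\nu(\Bbbk)$ has $t^{-\ell(w_\nu)}$ points, so the left side of
\eqref{Zsum} is $\overline M_{w_0\lambda}(C_\nu(\Bbbk))$. The right side is the same quantity, by
Theorem \ref{main}(b) and \eqref{piece}.
\end{proof}

\begin{remark}
Formula \eqref{Zsum} shows that, for every real $t$ with $0<t<1$, the function $Z_{\lambda\kappa}(q,t)$ is a
power series in $q$ with nonnegative coefficients. So $P_\lambda(q',t)-P_\lambda(q,t)$ is a nonnegative
combination of Hall--Littlewood polynomials whenever $0\le q\le q'\le1$.

At $q=t$ the polynomial $P_\lambda$ is the Weyl character $\chi_\lambda$ \cite{Mac2}. Hence
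$Z_{\lambda\kappa}(t,t)$ is Lusztig's $q$-analogue of weight multiplicity, the Kostka--Foulkes polynomial
$K_{\lambda\kappa}(t)$, which records the stalk of the intersection cohomology complex of
$\overline{\Gr^\lambda}$ at $[v_\kappa]$ \cite{Lu}, \cite{Kat}. Corollary \ref{Z} expresses it as a $p$-adic
integral and, in all types, as a sum of terms which are positive for $0<t<1$.
\end{remark}

\section{Local Weyl modules}

Let $\fg$ be the complex simple Lie algebra with root system $R$, and let $W(\lambda)$ be the graded local Weyl
module of $\fg\otimes\CC[u]$ with highest weight $\lambda$. The coefficients of $P_\lambda(q,t)$ are regular at
$t=0$, and by \cite{LNSSS} and \cite{CI} the graded character of $W(\lambda)$ is
\begin{equation}\label{gch}
\mathrm{ch}_q\,W(\lambda)=P_\lambda(q,0).
\end{equation}
The $P_\kappa(0,t)$ are unitriangular in the orbit sums, have coefficients in $\ZZ[t]$, and reduce to
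$\chi_\kappa$ at $t=0$. So the $Z_{\lambda\kappa}$ are also regular at $t=0$, and $Z_{\lambda\kappa}(q,0)$ is the
graded multiplicity in $W(\lambda)$ of the simple $\fg$-module of highest weight $\kappa$.

Now let $F=\CC(c_1,\ldots,c_\ell)$ be the function field of the complex Schubert variety
$\overline{\Gr^\lambda}$, where the $c_k$ are the coordinates on its open cell. Let $x\in C_{w_0\lambda}(F)$ be the
generic point. Let $\cV$ consist of the trivial valuation of $F$ and the \emph{divisorial valuations}
$\theta=N\,\ord_D$, where $N\in\ZZ_{>0}$ and $D$ is a prime divisor on a smooth model of $F$.

Each $\theta\in\cV$ makes $F$ a valued field, and so it gives a height $H(\theta)=H(x)$, a degree
$\deg\theta=\deg x$ and a reduction $\bar x$. Put $\wt(\theta)=\wt(\bar x)$, and let $\kappa(\theta)$ be the
dominant weight with $\bar x\in\Gr^{\kappa(\theta)}$. These two weights name the semi-infinite orbit and the orbit
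$\Gr^\kappa$ which contain the generic point of the centre of $\theta$. Define
\begin{equation}\label{A}
A(\theta)=N\bigl(1+\ord_D(dc_1\wedge\cdots\wedge dc_\ell)\bigr)+hH(\theta),
\end{equation}
and $A(\theta)=0$ for the trivial valuation. None of these invariants depends on a reduced word.
Remark \ref{Gor} shows that $A(\theta)$ is the usual \emph{log discrepancy} of $\theta$ on
$\overline{\Gr^\lambda}$.

\begin{thm}\label{MVthm}
Let $\lambda$ be a dominant weight.
\begin{enumerate}
\item[(a)] Every $\theta\in\cV$ satisfies $A(\theta)\ge\langle\lambda-\wt(\theta),\rho^\vee\rangle$. The set
$\cV_{\mathrm{wt}}$ on which equality holds is finite, and
$$
\sum_{\theta\in\cV_{\mathrm{wt}}}q^{\deg\theta}X^{\wt(\theta)}=\mathrm{ch}_q\,W(\lambda).
$$
\item[(b)] Every $\theta\in\cV$ satisfies $A(\theta)\ge\langle\lambda-\kappa(\theta),\rho^\vee\rangle$, which is
half of the codimension of $\Gr^{\kappa(\theta)}$. The set $\cV_{\mathrm{hw}}$ on which equality holds is finite, and
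$$
\sum_{\theta\in\cV_{\mathrm{hw}}}q^{\deg\theta}\chi_{\kappa(\theta)}=\mathrm{ch}_q\,W(\lambda).
$$
\end{enumerate}
\end{thm}

\begin{proof}
Fix a reduced word as in \eqref{deg}, an orientation, and $z_0=1$. For each walk $p$, the triangular system of
Theorem \ref{main}(d) can be solved for the $\xi_k$. This gives elements $\xi_1,\ldots,\xi_\ell$ of $F$, depending
only on $p$, with $F=\CC(\xi_1,\ldots,\xi_\ell)$.

Let $\theta\in\cV$. By Theorem \ref{main}(a) there is exactly one $p$ for which $\xi\in D_p$, and so $\theta$ has a
labelled walk $(p,\bm)$. In particular $\theta$ has a centre on $\mathrm{Spec}\,\CC[\xi_1,\ldots,\xi_\ell]$. Let
$A_\xi(\theta)$ be its log discrepancy on this affine space. Theorem \ref{main}(c) and (d) give
$$
A(\theta)=A_\xi(\theta)+\sum_km_k(e_k-1).
$$
We have
$$
A_\xi(\theta)\ \ge\ \sum_k\theta(\xi_k)\ \ge\ n^-(p)+\sum_km_k .
$$
The first inequality holds for any divisorial valuation centred on an affine space, and it is an equality exactly
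when $\theta$ is monomial in the coordinates \cite[Corollary 5.4]{JM}. The second follows from the definition of $D_p$.
Therefore
\begin{equation}\label{Aa}
A(\theta)\ge a(p,\bm),
\end{equation}
with equality exactly when $\theta$ is the monomial valuation $\theta_{p,\bm}$ which takes on $\xi_k$ the value
$m_k$ at a fold, $1$ at a negative crossing and $0$ at a positive crossing. Conversely, for every labelled walk,
$\theta_{p,\bm}$ is a multiple of the order along a toric divisor or is trivial. It therefore lies in $\cV$, and its
labelled walk is $(p,\bm)$. By \eqref{deg}, $\deg\theta=\deg(p,\bm)$.

(a) Use the periodic orientation, so that $\wt(\theta)=\wt(p)$. By \eqref{pos}, only finitely many labelled walks
have a given value of $a(p,\bm)$. So \eqref{Psum} is the expansion of $P_\lambda(q,t)$ as a Laurent series in $t$.
Its lowest coefficient is the sum of $q^{\deg(p,\bm)}X^{\wt(p)}$ over the labelled walks which minimize
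$a(p,\bm)-\langle\lambda-\wt(p),\rho^\vee\rangle$, and no cancellation can occur in this sum. Since
$P_\lambda(q,t)$ is regular and nonzero at $t=0$, the minimum is $0$ and the sum is $P_\lambda(q,0)$. Now (a)
follows from \eqref{Aa} and \eqref{gch}.

(b) Use the Bruhat orientation, so that $\wt(p)\in W_0\kappa(\theta)$. Sum \eqref{Zsum} over $\nu\in W_0\kappa$. We
have $\ell(w_\nu)\le2\langle\kappa,\rho^\vee\rangle$, with equality only for $\nu=w_0\kappa$. Hence
$$
\sum_{\wt(p)\in W_0\kappa}q^{\deg(p,\bm)}\,t^{a(p,\bm)-\langle\lambda-\kappa,\rho^\vee\rangle}(1-t)^{f(p)}
=Z_{\lambda\kappa}(q,t)\,\bigl(1+O(t)\bigr).
$$
The right side is regular at $t=0$. As in (a), every labelled walk in the sum has
$a(p,\bm)\ge\langle\lambda-\kappa,\rho^\vee\rangle$, and those with equality have generating function
$Z_{\lambda\kappa}(q,0)$. Now (b) follows from \eqref{Aa}.
\end{proof}

\begin{remark}\label{Gor}
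Let $\phi$ be the $v_{w_0\lambda}$-coordinate on $V$. Then $dc_1\wedge\cdots\wedge dc_\ell\otimes\phi^h$ is a rational
section of the canonical sheaf twisted by $\mathcal O(h)$, and its order along a prime divisor $D$ is $A(\ord_D)-1$.
The variety $\overline{\Gr^\lambda}$ is normal \cite{Ku}, and its boundary has codimension at least $2$. So the only
divisors outside the open cell are the closures of the cells $C_{s_iw_0\lambda}$ with $i\ge1$ and
$\langle w_0\lambda,\alpha_i^\vee\rangle<0$. For a word with $i_1=i$, such a divisor is given by $\xi_1=0$ in the chart
whose only fold is the first step. There $A=e_1$, and $e_1=1$ by the proof of Lemma \ref{inv}. Hence the canonical sheaf
is $\mathcal O(-h)$, and \eqref{A} is the log discrepancy.
\end{remark}

\begin{remark}
A valuation has degree $0$ exactly when its centre meets the smooth orbit $\Gr^\lambda$. Its log discrepancy is then at
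least the codimension of the centre, with equality only for the order of vanishing along the centre. So the degree $0$
part of Theorem \ref{MVthm}(a) says that the semi-infinite orbit of weight $\nu$ meets $\Gr^\lambda$ in codimension at
least $\langle\lambda-\nu,\rho^\vee\rangle$, and that the components of this codimension are counted by the $\nu$ weight
space of the simple module. This is the count of \cite{MV}.
\end{remark}

\begin{remark}
Lowering a label lowers $a(p,\bm)$ and does not change $\wt(p)$. So an element $\theta_{p,\bm}$ of $\cV_{\mathrm{wt}}$ has
$m_k=0$ at the positive folds and $m_k=1$ at the negative folds, and it is determined by $p$. The walks whose Ram--Yip
terms survive at $t=0$ are described by the quantum Bruhat graph in \cite{LNSSS} and \cite{OS}. Our set
$\cV_{\mathrm{wt}}$ is defined without a reduced word, so it gives canonical bijections, preserving weight and degree,
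between the sets of walks that index it for different words.

In type $A$ one has $P_\lambda(q,0)=\sum_\kappa K_{\kappa'\lambda'}(q)s_\kappa$. So, on the valuations
$\theta\in\cV_{\mathrm{hw}}$ with $\kappa(\theta)=\kappa$, the order of contact has the same distribution as the charge on
the tableaux of shape $\kappa'$ and content $\lambda'$.
\end{remark}

\section{Examples}

\subsection{Type $A_1$}

Take $\lambda=\alpha$ and $\mu=-\alpha$. Then $\omega=0$, $h=2$ and $w_\mu=s_1s_0$, with $(j_1,e_1)=(2,1)$ and
$(j_2,e_2)=(1,1)$. Up to signs,
$$
v(x)=(1,\ c_1,\ c_1^2;\ c_2)
$$
in a basis of vectors of weights $-\alpha,0,\alpha,0$, of which the first three span the image of $\pr$. The Schubert
variety is a quadric cone in $\PP^3$ with vertex $[v_0]$. The four walks give the following pieces of $F^2$, and the
following contributions to $E_{-\alpha}$ in Theorem \ref{E}.
$$
\begin{array}{l|l|c}
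\hbox{walk}&\hbox{piece}&\hbox{contribution}\\ \hline
\hbox{negative crossing, negative crossing}&|c_1|<1,\ |c_2|<1&X^{-\alpha}\rule{0pt}{14pt}\\[6pt]
\hbox{negative crossing, positive fold}&|c_1|<1,\ |c_2|\ge1&\dfrac{1-t}{1-qt}\\[10pt]
\hbox{positive fold, positive crossing}&|c_1|\ge1,\ |c_2|\le|c_1|^2&X^{\alpha}\dfrac{1-t}{1-q^2t}\\[10pt]
\hbox{positive fold, negative fold}&|c_1|\ge1,\ |c_2|>|c_1|^2&\dfrac{1-t}{1-q^2t}\cdot\dfrac{(1-t)q}{1-qt}
\end{array}
$$
These are the four terms found in \cite[\S4.1]{RY}. Using $q^{\deg}$ in place of $q^H$ replaces $q^2t$ by $t$, and
Theorem \ref{P} gives
$$
P_\alpha(q,t)=X^\alpha+X^{-\alpha}+\frac{(1+q)(1-t)}{1-qt}.
$$

The set $\cV_{\mathrm{wt}}$ has four elements. They are the trivial valuation, the order along the line $c_1=0$, the order
at the point $c_1=c_2=0$, and the order along the exceptional curve over the vertex. Their log discrepancies are $0,1,2,1$,
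and they contribute $X^\alpha$, $1$, $X^{-\alpha}$ and $q$. The first three come from the Mirkovi\'c--Vilonen cycles, and the
fourth comes from the negative fold.

\subsection{The highest short root}

Let $R$ be arbitrary and $\lambda=\varphi$. Then $w_\lambda=s_0$, with $(j_1,e_1)=(1,h-1)$, and the boundary of $\Gr^\lambda$
is the point $[v_0]$. The measure $\overline M_\lambda$ gives this point the mass $(1-t)qt^{h-1}/(1-qt^{h-1})$. Comparing
total masses at $q=0$ shows that the multiple in Lemma \ref{inv} is
$$
\Pi(t)=\sum_{\nu\in W_0\varphi}t^{\,2\langle\varphi,\rho^\vee\rangle-\ell(w_\nu)},
$$
the Poincar\'e polynomial of the orbit $W_0\varphi$. Corollary \ref{Z} gives
$$
P_\varphi(q,t)=P_\varphi(0,t)+t^{\,h-1-\langle\varphi,\rho^\vee\rangle}\ \frac{q\,(1-t)\,\Pi(t)}{1-qt^{h-1}} .
$$
In type $A_2$ the last term is $q(1+t)(1-t^3)/(1-qt^2)$, in agreement with \cite[\S4.2]{RY}. At $q=t$ it becomes the
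Kostka--Foulkes polynomial $t+t^2$.

The blow-up of $[v_0]$ has log discrepancy $h-1$. If $R$ is simply laced then $h-1=\langle\varphi,\rho^\vee\rangle$, this
valuation belongs to $\cV_{\mathrm{hw}}$, and $W(\varphi)=\fg\oplus\CC$ with the trivial summand in degree $1$. Otherwise
$h-1>\langle\varphi,\rho^\vee\rangle$, only the trivial valuation belongs to $\cV_{\mathrm{hw}}$, and $W(\varphi)$ is simple.

\end{document}
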